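# R-equivalence on the spinor group of an algebra with involution

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a semisimple group over a field $K$. Two points of $G(K)$ are *R-equivalent* if they are the values at $0$ and $1$ of a rational map $\mathbf A^1\dashrightarrow G$. The classes form a group $G(K)/R$, which is the basic obstruction to the rationality of $G$.

For classical groups this group is largely known. The adjoint case is due to Merkurjev [M2]. For $G$ simply connected, it is $SK_1$ in inner type $A$ [V] and the unitary analogue in outer type $A$ [C-M1]. It is trivial in type $C$. For the spinor group of a quadratic form, Chernousov and Merkurjev [C-M2], building on work of Rost [R1], identified it with the kernel of the norm map $A_0(X,K_1)\to K^*$, where $X$ is the associated quadric.

One simply connected classical family has remained open (see the introduction of [A-C-P]): the groups $\mathbf{Spin}(A,\sigma)$, where $\sigma$ is an orthogonal involution on a non-split central simple algebra $A$. Norm maps on their R-equivalence classes were constructed in [C-M1]. When $\sigma$ is isotropic, $G(K)/R$ is a Whitehead group, described in [M-Y]. Our aim is to compute it for every $A$ and every $\sigma$.

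Let $X$ be the involution variety of $(A,\sigma)$, a twisted form of a quadric. For a finite extension $F/K$, an element $u\in F^*$ and a zero-cycle $z$ of even degree $2d$ on $X_F$, consider the element
$$\bigl(\mathrm{cor}_{F/K}(u\cdot z),\ N_{F/K}(u)^{-d}\bigr)\ \in\ A_0(X,K_1)\oplus K^* .$$
Let $B(K)$ be the quotient of $A_0(X,K_1)\oplus K^*$ by the subgroup these elements generate. The formula $\nu(\alpha,a)=N(\alpha)\,a^2$ defines a homomorphism $\nu:B(K)\to K^*$.

**Theorem.** *Let $K$ be an infinite field of characteristic $\ne2$, let $A$ be a central simple $K$-algebra of degree $\ge3$ with an orthogonal involution $\sigma$, and put $G=\mathbf{Spin}(A,\sigma)$.*

a) *The group $G(K)/R$ is canonically isomorphic to the kernel of $\nu:B(K)\to K^*$.*

b) *If $A$ has index $\le2$, it is isomorphic to the kernel of $N:A_0(X,K_1)\to K^*$.*

c) *It depends only on the class of extensions of $K$ over which $X$ has a rational point.*

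d) *For every smooth projective compactification $\overline G$ of $G$, the map $G(K)/R\to CH_0(\overline G)$ is injective.*

This completes the computation of $G(K)/R$ for simply connected classical groups in characteristic $\neq2$. For split $A$ it gives a short proof of the theorem of [C-M2]. The formula of b) fails in index $4$ (Remark 5.2). Trialitarian and exceptional groups are not treated here.

As in [R1] and [C-M2], we work with the whole Clifford group. The idea of lifting functions on rational varieties by means of the norm principle comes from [C-M1] and [C-M2]. Products of pairs of vectors are not available when $A$ is not split, so we use eigenlines instead. The group $B(K)$ is designed so that the resulting invariant has no residues.

## Notation

Throughout, $K$ is an infinite field of characteristic $\neq2$, and $(A,\sigma)$ is as in the theorem, of degree $n=2m$ or $2m+1$. We denote by $\Gamma$ the (special) Clifford group ([K-M-R-T], §13 and §23). It fits into exact sequences
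$$1\to\mathbf G_m\to\Gamma\xrightarrow{\ \chi\ }\mathbf O^+(A,\sigma)\to1,\qquad 1\to G\to\Gamma\xrightarrow{\ \mu\ }\mathbf G_m\to1,$$
and $\mu(a)=a^2$ for a scalar $a$. We write $RG(K)$ for the subgroup of elements of $G(K)$ that are R-equivalent to $1$.

The variety $X$ parameterizes the right ideals $I\subset A$ of reduced dimension $1$ with $\sigma(I)I=0$. An extension $F$ of $K$ is an *isotropy field* if $X(F)\neq\emptyset$, that is, if $A_F$ is split and $\sigma_F$ is isotropic.

The group $A_0(X,K_1)$ is generated by pairs $(x,u)$, with $x$ a closed point of $X$ and $u\in K(x)^*$. These are multiplicative in $u$, and are subject to the relations given by tame symbols on curves in $X$.

# Part I: The group of R-equivalence classes

## 1. The cycle module $\mathcal B$

**(1.1)** We use Rost's theory of cycle modules [R2]. For $F$ finitely generated over $K$, put $M_j(F)=A_0(X_F,K_j)$. Thus $M_0(F)=CH_0(X_F)$, and $M_j=0$ for $j<0$. By [R2], §7, $M_*$ is a cycle module, and the push-forward $N:M_*\to K_*$ to Milnor $K$-theory is a morphism of cycle modules. Hence so is
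$$\nu=N+2:\ M_*\oplus K_*\longrightarrow K_* .$$
Let $J_0(F)$ be the kernel of $\nu$ in degree $0$. It consists of the pairs $(z,-d)$ with $\deg z=2d$. Put
$$J_j(F)=\sum_{F'/F\ \mathrm{finite}}\mathrm{cor}_{F'/F}\bigl(K_j(F')\cdot J_0(F')\bigr),\qquad \mathcal B_*=(M_*\oplus K_*)/J_* .$$
Then $\mathcal B_1(K)$ is the group $B(K)$ of the introduction.

**Lemma 1.2.** *The quotient $\mathcal B_*$ is a cycle module, and $\nu$ induces a morphism $\mathcal B_*\to K_*$. An element $\beta\in\mathcal B_1(F)$ with $\nu(\beta)=1$ has all its residues equal to zero.*

*Proof:* The subgroups $J_0$ are stable under restriction, corestriction and specialization, because $\nu$ commutes with these maps. Their residues vanish for degree reasons.

It follows that $J_*$ is stable under restriction, by the double coset rule R1c of [R2], and under multiplication by $K_*$, by the projection formula. It is stable under corestriction by definition. It is stable under residues by the rules R3b and R3f, which compute the residue of a corestriction and of a product. The axioms of a cycle module then pass to the quotient.

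The map $\nu$ vanishes on $J_*$, and by construction it is injective on $\mathcal B_0$. Since $\nu(\partial\beta)=\partial\,\nu(\beta)=0$, we get $\partial\beta=0$. ∎

**Corollary 1.3.** *If $\beta\in\mathcal B_1(K(t))$ satisfies $\nu(\beta)=1$, its specializations at $t=0$ and $t=1$ are equal.*

*Proof:* An element of a cycle module over $K(t)$ with no residues on $\mathbf A^1$ comes from $K$ ([R2], Prop. 2.2). ∎

## 2. Lifting spinor norms

**(2.1)** The group $\mathbf O^+(A,\sigma)$ is rational, by the Cayley transform. Hence so is $\Gamma$, and every $\gamma\in\Gamma(K)$ is joined to $1$ by a rational path $\gamma(t)$. For $\gamma'\in\Gamma(K)$, the commutator $[\gamma(t),\gamma']$ is a path in $G$. Therefore
$$\mathcal G(K):=\Gamma(K)/RG(K)$$
is an abelian group. The kernel of $\mu:\mathcal G(K)\to K^*$ is $G(K)/R$.

We will need two known results.

a) *The norm principle.* Let $L$ be an extension of $K$, and $F$ a finite extension of $L$ which is an isotropy field. Then $N_{F/L}(F^*)\subset\mu(\Gamma(L))$.

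Indeed $\mu(\Gamma(F))=F^*$, and every element of $\mathbf O^+(A,\sigma)(F)$ is R-trivial. For $F/L$ separable, the assertion is then the theorem of Gille [G] and Merkurjev [M1]: the norm of the spinor norm of an R-trivial element is a spinor norm. In general, $F$ has odd degree over the separable closure $F_s$ of $L$ in $F$. So $F_s$ splits $A$, and it is an isotropy field by Springer's theorem.

b) *The Grothendieck–Serre property* [F-P]. Over a regular semilocal domain containing an infinite field, a generically trivial torsor under a reductive group is trivial.

**(2.2)** Let $U$ be a non-empty open subset of an affine space over $K$. We call an invertible function $f$ on $U$ *admissible* if it belongs to $\mu(\Gamma(K(U)))$. The admissible functions form a group.

Let $f$ be admissible, and let $a,b\in U(K)$. Apply (2.1 b) to the $G$-torsor $\mu^{-1}(f)$. We obtain a rational map $\gamma:U\dashrightarrow\Gamma$, defined at $a$ and $b$ (or at any given finite set of points), with $\mu\circ\gamma=f$. Put
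$$[f]_a^b=\gamma(a)\,\gamma(b)^{-1}\ \in\mathcal G(K).$$
Two choices of $\gamma$ differ by a rational map $U\dashrightarrow G$ defined at $a$ and $b$. Restricting this map to a line through $a$ and $b$ shows that $[f]_a^b$ does not depend on the choice.

The following rules are immediate.

- (i) $[ff']_a^b=[f]_a^b\,[f']_a^b$ and $[f]_a^b\,[f]_b^c=[f]_a^c$.
- (ii) $[f]_a^b=1$ if $f$ is an admissible constant. For any invertible function $g$, the function $g^2$ is admissible, and $[g^2]_a^b$ is the class of the scalar $g(a)/g(b)$.
- (iii) For a morphism $p:U'\to U$, the function $f\circ p$ is admissible, and $[f\circ p]_a^b=[f]_{p(a)}^{p(b)}$.

**(2.3)** Let $F$ be an isotropy field, finite over $K$. The Weil restriction $R_{F/K}\mathbf G_m$ is open in an affine space, and the function $N_{F/K}$ on it is admissible by (2.1 a). We put
$$\varphi_F(u)=[N_{F/K}]_u^1\qquad(u\in F^*).$$
Clearly $\mu(\varphi_F(u))=N_{F/K}(u)$.

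The rules above, applied to multiplication by $u'$, give $[N_{F/K}]_{uu'}^{u'}=[N_{F/K}]_u^1$. Thus $\varphi_F:F^*\to\mathcal G(K)$ is a homomorphism. For a finite extension $F'/F$, rule (iii) gives
$$\varphi_{F'}=\varphi_F\circ N_{F'/F}.\tag{2.3 a}$$

## 3. The reciprocity law

**(3.1)** Let $C$ be a regular integral projective curve over $K$, with a morphism $C\to X$. Its function field and all its residue fields are isotropy fields. For a closed point $Q$ we write $\varphi_Q=\varphi_{K(Q)}$. For $f,g\in K(C)^*$ we put
$$\langle f,g\rangle=\prod_{Q}\varphi_Q\bigl(\partial_Q\{f,g\}\bigr),$$
where $\partial_Q$ is the tame symbol. This defines a homomorphism $K_2(K(C))\to\mathcal G(K)$. We shall prove that it is trivial.

**Lemma 3.2.** *If the divisors of $f$ and $g$ have disjoint supports, then $\langle f,g\rangle=1$.*

*Proof:* This is clear if both functions are algebraic over $K$. By antisymmetry we may therefore assume that $f$ defines a finite morphism $C\to\mathbf P^1$. Let $t$ be the coordinate on $\mathbf P^1$, and $Ng\in K(t)^*$ the norm of $g$. We compute $[Ng]_0^\infty$ in two ways.

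Choose an open set $V\subset\mathbf P^1$ containing $0$ and $\infty$ but not $1$, over which $f_*\mathcal O_C$ is free, of rank $r$ say, and $g$ is invertible. Let $U\to V$ be the scheme of units of $f_*\mathcal O_C$. It is open in $V\times\mathbf A^r$, hence in an affine space. The norm $\mathsf n:U\to\mathbf G_m$ is admissible, because its generic value is a norm from an extension of $K(C)$.

The functions $g$ and $1$ are sections of $U\to V$, along which $\mathsf n$ restricts to $Ng$ and to $1$. Denote by $g_0,1_0$ and $g_\infty,1_\infty$ their values over $0$ and $\infty$. Then
$$[Ng]_0^\infty=[\mathsf n]_{g_0}^{g_\infty}=[\mathsf n]_{g_0}^{1_0}\,\bigl([\mathsf n]_{g_\infty}^{1_\infty}\bigr)^{-1}.$$
On the fibre of $U$ over $0$, the function $\mathsf n$ is $y\mapsto\prod_{f(Q)=0}N_{K(Q)/K}(y(Q))^{v_Q(f)}$. A similar formula holds over $\infty$. Hence
$$[Ng]_0^\infty=\prod_Q\varphi_Q(g(Q))^{v_Q(f)} .$$

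On the other hand, comparing divisors on $\mathbf P^1$ gives a constant $c\in K^*$ with
$$Ng=c\ \prod_Q N_{K(Q)/K}\Bigl(\frac{f(Q)-t}{1-t}\Bigr)^{v_Q(g)} .$$
The constant $c$ is admissible, since all the other terms are. The map $t\mapsto(f(Q)-t)/(1-t)$ takes the value $f(Q)$ at $0$ and the value $1$ at $\infty$. Hence
$$[Ng]_0^\infty=\prod_Q\varphi_Q(f(Q))^{v_Q(g)} .$$
The equality of the two expressions is the assertion. ∎

**Proposition 3.3.** *One has $\langle f,g\rangle=1$ for all $f,g\in K(C)^*$.*

*Proof:* Let $S$ be a finite set of closed points containing the supports of the divisors of $f$ and $g$. By weak approximation, choose one after the other functions $f_P,g_P$ for $P\in S$. Each is to have order $1$ at $P$, and order $0$ at every other point which lies in $S$ or in the divisor of a function already chosen.

Write $f=f'\prod f_P^{v_P(f)}$ and $g=g'\prod g_P^{v_P(g)}$. Among the pairs formed by a factor of $f$ and a factor of $g$, only the pairs $(f_P,g_P)$ have divisors with a common point. Lemma 3.2 gives
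$$\langle f,g\rangle=\prod_{P\in S}\langle f_P,g_P\rangle^{v_P(f)\,v_P(g)} .$$

Consider the pairs of functions of order $1$ at $P$ whose divisors meet only at $P$. Applying the formula to two such pairs, with the same set $S$, shows that $\langle\ ,\ \rangle$ takes the same value $\delta(P)$ on both. Thus $\langle f,g\rangle=\prod_P\delta(P)^{v_P(f)v_P(g)}$ for all $f,g$.

By Riemann–Roch, for every large $r$ there is a function $h$ whose divisor of zeros is $rP$. The divisors of $h$ and $h/(h-1)$ meet only at $P$, where both functions have order $r$. Moreover
$$\{h,h/(h-1)\}=\{h,-h\}-\{h,1-h\}=0 .$$
So $\delta(P)^{r^2}=1$ for all large $r$, and therefore $\delta(P)=1$. ∎

**Proposition 3.4.** *There is a unique homomorphism $\Phi:B(K)\to\mathcal G(K)$ which maps $(x,u)$ to $\varphi_{K(x)}(u)$ and maps $a\in K^*$ to the class of the scalar $a$. It satisfies $\mu\circ\Phi=\nu$.*

*Proof:* The relations defining $A_0(X,K_1)$ are respected, by (2.3 a) and by Prop. 3.3 applied to the normalizations of the curves in $X$.

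Now let $F/K$ be finite, let $u\in F^*$, and let $z=\sum n_iy_i$ be a zero-cycle of degree $2d$ on $X_F$. By (2.3 a), the image of $\mathrm{cor}_{F/K}(u\cdot z)$ is $\prod_i\varphi_{F(y_i)}(u)^{n_i}$. The restriction of $N_{F(y_i)/K}$ to $R_{F/K}\mathbf G_m$ is $N_{F/K}^{\deg y_i}$. So this product equals $[N_{F/K}^{2d}]_u^1$, which by (2.2 ii) is the class of the scalar $N_{F/K}(u)^d$. Hence the relations defining $B(K)$ are respected too.

The identity $\mu\circ\Phi=\nu$ holds on generators. ∎

## 4. Eigenlines

**(4.1)** Let $\Gamma^\circ\subset\Gamma$ be the open set of elements $\gamma$ such that $\chi(\gamma)$ has $n$ distinct eigenvalues. Let $F$ be an extension of $K$, and let $\gamma\in\Gamma^\circ(F)$.

Over a separable closure of $F$, the element $\chi(\gamma)$ is a rotation of a quadratic space. The eigenvalue $-1$ has even multiplicity, so it does not occur. The eigenvalue $1$ occurs only for $n$ odd. The other $2m$ eigenlines are isotropic, and they come in pairs $\ell,\ell'$ with inverse eigenvalues.

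These $2m$ lines form a finite étale subscheme $\operatorname{Spec}E\subset X_F$. The eigenvalues define an element $u\in E^*$, and $1+u$ is invertible. We denote by $i:E^*\to A_0(X_F,K_1)$ the natural map.

**Lemma 4.2.** *There is a unique homomorphism $y:R_{E/F}\mathbf G_m\to\Gamma_F$ such that $\mu(y(c))=N_{E/F}(c)$ and $\chi(y(c))$ acts on each line $\ell$ by $c_\ell/c_{\ell'}$.*

*Proof:* The two conditions determine $(\chi,\mu)\circ y$, and $(\chi,\mu)$ has finite kernel. This gives uniqueness. By Galois descent, it is then enough to construct $y$ over a separable closure.

For each of the $m$ pairs, choose $e\in\ell$ and $e'\in\ell'$ with $ee'+e'e=1$ in the Clifford algebra. The element $c_\ell\,ee'+c_{\ell'}\,e'e$ has spinor norm $c_\ell c_{\ell'}$. Conjugation by it multiplies $e$ by $c_\ell/c_{\ell'}$, multiplies $e'$ by the inverse, and fixes the orthogonal complement of $\ell\oplus\ell'$. Take for $y(c)$ the product of these $m$ commuting elements. ∎

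**(4.3)** Since $(1+u_\ell)/(1+u_{\ell'})=u_\ell$, the elements $\gamma$ and $y(1+u)$ have the same image under $\chi$. So $\gamma=y(1+u)\,a$ for a unique $a\in F^*$. We put
$$\psi(\gamma)=\bigl(i(1+u),\,a\bigr)\ \in B(F).$$
This construction has the following properties.

- a) $\nu(\psi(\gamma))=\mu(\gamma)$, and $\psi(b\gamma)=\psi(\gamma)+(0,b)$ for $b\in F^*$.
- b) For $\gamma\in\Gamma^\circ(K)$, the element $\Phi(\psi(\gamma))$ is the class of $\gamma$.
- c) Let $\mathcal O$ be the local ring of a smooth $K$-variety at a point of codimension $1$, and let $\gamma\in\Gamma^\circ(\mathcal O)$ have reduction $\bar\gamma$. Then $\psi(\gamma)$ is unramified, with specialization $\psi(\bar\gamma)$.

Property a) is clear.

For b), write $E$ as a product of fields $E_j$. For $c=(c_j)\in E^*$ we have $\Phi(i(c))=\prod_j\varphi_{E_j}(c_j)=[N_{E/K}]_c^1$. This is the class of $y(c)$, because $y$ is a lift of $N_{E/K}$.

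For c), observe that (4.1) and (4.2) make sense over $\mathcal O$, by étale descent. The eigenlines form a subscheme of $X_{\mathcal O}$ which is finite étale over $\mathcal O$, the function $1+u$ is a unit on it, and $a\in\mathcal O^*$. So the residue is zero, and specialization is restriction to the closed fibre.

Part a) of the theorem follows from the next result, by taking the kernels of $\nu$ and $\mu$.

**Proposition 4.4.** *The homomorphism $\Phi:B(K)\to\mathcal G(K)$ is bijective.*

*Proof:* Since $G$ is unirational and $K$ is infinite, $RG(K)$ is Zariski dense in $G$. As $\chi(G)=\mathbf O^+(A,\sigma)$, every class in $\mathcal G(K)$ has a representative in $\Gamma^\circ(K)$. Surjectivity now follows from (4.3 b).

Let $\xi=\bigl(\sum_j(x_j,u_j),\,b\bigr)$ be in the kernel of $\Phi$. Let $\mathcal O$ be the semilocal ring of $\mathbf A^1$ at $0$ and $1$. Put
$$\alpha=\sum_j\bigl(x_j,\ t+(1-t)u_j\bigr)\in A_0(X_{K(t)},K_1),\qquad f=N(\alpha)\in\mathcal O^* .$$
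The element $\alpha$ specializes to $\sum_j(x_j,u_j)$ at $t=0$, and to $0$ at $t=1$. By (2.2 iii) the function $f$ is admissible, and $[f]_0^1=\prod_j\varphi_{K(x_j)}(u_j)$.

Choose $\gamma\in\Gamma(\mathcal O)$ with $\mu(\gamma)=f$. Since $f(1)=1$, we may assume that $\gamma(1)=1$. Then $\Phi(\xi)$ is the class of $b\,\gamma(0)$, so this element lies in $RG(K)$. After multiplying $\gamma$ by a suitable element of $G(\mathcal O)$, we get $\gamma(0)=b^{-1}$ and $\gamma(1)=1$.

Multiply $\gamma$ further by a constant $g\in G(K)\cap\Gamma^\circ$. We now have
$$\gamma\in\Gamma^\circ(\mathcal O),\qquad\mu(\gamma)=f,\qquad\gamma(0)=b^{-1}g,\qquad\gamma(1)=g .$$
The element $\beta=\psi(\gamma)-(\alpha,1)$ of $B(K(t))$ satisfies $\nu(\beta)=1$. By (4.3 a) and (4.3 c), it specializes to $\psi(g)-\xi$ at $t=0$ and to $\psi(g)$ at $t=1$. Corollary 1.3 gives $\xi=0$. ∎

# Part II: Consequences

## 5. Algebras of small index

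**Proposition 5.1.** *If $A$ has index $\le2$, the natural map $A_0(X,K_1)\to B(K)$ is bijective.*

*Proof:* We use the theorem that the degree map $CH_0(X_F)\to\mathbf Z$ is injective for every extension $F$ of $K$ ([Kr], [C-M3]).

The algebra $A$ has a right ideal of reduced dimension $2$. It defines a twisted line in the Severi–Brauer variety of $A$, which either lies in $X$ or meets $X$ in a scheme of length $2$. In both cases $X$ carries a zero-cycle $z_0$ of degree $2$.

A zero-cycle $z$ of degree $2d$ on $X_F$ is then equivalent to $d\,z_0$. By the projection formula, $\mathrm{cor}_{F/K}(u\cdot z)=N_{F/K}(u)^d\cdot z_0$. So $J_1(K)$ consists exactly of the elements $(a\cdot z_0,\,a^{-1})$ with $a\in K^*$. This subgroup is a complement of $A_0(X,K_1)$ in $A_0(X,K_1)\oplus K^*$. ∎

This proves part b) of the theorem.

*Remark* 5.2. The hypothesis on the index is needed. Suppose that $\sigma$ is isotropic. Then $X$ is stably birational to the Severi–Brauer variety of $A$. The group $A_0(X,K_1)$ is a stable birational invariant [K-M], so the kernel of $N$ is $SK_1(A)$ by [M-S]. This group can be non-trivial when $A$ is Brauer equivalent to a biquaternion algebra [P]. But in that case $G$ is rational (see [Ce], Thm. 2.7), so $G(K)/R$ is trivial.

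## 6. Change of involution

Let $(A',\sigma')$ be a second $K$-algebra with orthogonal involution, of any degree $\geq3$. We mark the corresponding objects with a prime.

**Proposition 6.1.** *Suppose that every isotropy field of $(A,\sigma)$ is an isotropy field of $(A',\sigma')$. Then there is a unique homomorphism $\mathcal G(K)\to\mathcal G'(K)$ which is the identity on scalars and maps $\varphi_F(u)$ to $\varphi'_F(u)$. It commutes with $\mu$. It is bijective if the two classes of isotropy fields coincide.*

*Proof:* The residue fields of the points of $X$ are isotropy fields for $(A',\sigma')$, and §3 uses nothing else about $X$. So that section also yields a homomorphism $B(K)\to\mathcal G'(K)$ which maps $(x,u)$ to $\varphi'_{K(x)}(u)$ and scalars to scalars.

Compose it with $\Phi^{-1}$. By (2.3 a), the composite maps $\varphi_F(u)$ to $\varphi'_F(u)$ for every finite isotropy field $F$ of $(A,\sigma)$. These elements and the scalars generate $\mathcal G(K)$, which gives uniqueness and compatibility with $\mu$. If the two classes coincide, the maps in the two directions are inverse to each other on generators. ∎

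This proves part c) of the theorem.

*Examples* 6.2. a) If $\sigma$ becomes isotropic over every splitting field of $A$, then $G(K)/R$ depends only on the Brauer class of $A$.

b) Let $\sigma$ be adjoint to a hermitian form $\pi\otimes h$, where $\pi$ is an $r$-fold Pfister form and the algebra adjoint to $h$ has degree $\ge2$. Let $\sigma'$ be adjoint to a non-degenerate subform, with $\deg A'>\deg A-2^r$. Over a splitting field of $A$, an isotropic multiple of $\pi$ of this dimension has Witt index at least $2^r$, so the subform is isotropic as well. The isotropy fields are therefore the same, and $G'(K)/R\cong G(K)/R$.

## 7. Zero-cycles

**Proposition 7.1.** *Let $\overline G$ be a smooth projective compactification of $G$. Two points of $G(K)$ which are rationally equivalent on $\overline G$ are R-equivalent on $G$.*

*Proof:* Let $\eta\in G(K(G))$ be the generic point. We have $\nu(\psi(\eta))=1$. By Lemma 1.2, $\psi(\eta)$ is unramified at every divisor of $\overline G$.

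An unramified element of a cycle module on a smooth projective variety can be evaluated on zero-cycles, and the result depends only on the class in $CH_0$ ([M3], §2). Its value at a rational point is obtained by successive specializations along a regular system of parameters ([R2], §12). By (4.3 c), the value of $\psi(\eta)$ at a point $g\in G(K)\cap\Gamma^\circ$ is $\psi(g)$.

Now let $g,g'\in G(K)$ be rationally equivalent. R-equivalence implies rational equivalence, so we may move both points into $\Gamma^\circ$. Then $\psi(g)=\psi(g')$, and $g,g'$ are R-equivalent by (4.3 b). ∎

This proves part d). In particular, if $\overline G$ is universally $CH_0$-trivial, then $G(F)/R$ is trivial for every extension $F$ of $K$.
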